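\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[A Liouville theorem for a non-variational parabolic system]{Ancient solutions and ODE blowup up to the critical hyperbola for a non-variational parabolic system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35K40, 35B53, 35B44; Secondary: 35K57, 35K58.}
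\keywords{Ancient solution, Liouville theorem, Type I blowup, Lane--Emden system, Unequal diffusivities}

\begin{document}

\begin{abstract}
We study nonnegative solutions of the system
$$\partial_t u=\Delta u+v^p,\qquad \partial_t v=\mu\Delta v+u^q$$
in $\RN$, with $p,q>1$ and $\mu>0$. We assume that $(p,q)$ lies below the critical hyperbola, and that the exponent in the equation with the smaller diffusivity is at most $2$. The second condition follows from the first for every $\mu$ if $N\ge12$, and for $\mu=1$ if $N\ge 6$. We prove that every solution defined for all negative times is independent of $x$. No symmetry, monotonicity or growth condition is imposed, and the hyperbola is sharp. It follows that every blowup solution is of Type I and behaves like a solution of the associated ODE near each blowup point. The elliptic Lane--Emden theorem is used as an input. There are two main difficulties: the energy of the system is not monotone, and no analogue of the Giga--Kohn formula is known. We overcome the first by correcting the energy with a convex function of $\partial_tu$. We overcome the second by an estimate on the negative part of $\partial_tu$, which comes from an obstacle problem in space and time and uses no Gaussian weight.
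\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the formation of singularities in the system
\begin{equation}\label{PS}
\partial_t u=\Delta u+v^p,\qquad \partial_t v=\mu\Delta v+u^q,
\end{equation}
posed in $\RN$, $N\ge1$, with
$$p,q>1,\qquad \mu>0.$$
By a \emph{solution} of \eqref{PS} we always mean a classical solution with $u,v\ge0$. Bounded nonnegative data at $t=0$ generate a unique solution on a maximal interval $(0,T)$. If $T<\infty$, the solution is unbounded as $t\to T$, and $a\in\RN$ is called a \emph{blowup point} if $u+v$ is unbounded near $(a,T)$. A solution defined in $\RN\times(-\infty,0)$ is called \emph{ancient}. Let
$$\alpha=\frac{p+1}{pq-1},\qquad\beta=\frac{q+1}{pq-1},$$
and define $\Gamma,\gamma>0$ by $\gamma^p=\alpha\Gamma$, $\Gamma^q=\beta\gamma$. Then
\begin{equation}\label{ODE}
\bar u_T(t)=\Gamma(T-t)^{-\alpha},\qquad \bar v_T(t)=\gamma(T-t)^{-\beta}
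\end{equation}
solves \eqref{PS}. Blowup is of \emph{Type I} if $u\le C\bar u_T$ and $v\le C\bar v_T$ for $t$ near $T$.

\medskip

For the scalar equation
\begin{equation}\label{scalar}
\partial_tu=\Delta u+u^p,\qquad (N-2)p<N+2,
\end{equation}
Giga and Kohn \cite{GK85,GK87,GK89} proved that blowup is of Type I and is governed by the ODE $u'=u^p$ at each blowup point. Merle and Zaag \cite{MZ98,MZ00} showed that ancient solutions with a Type I bound do not depend on $x$, and Quittner \cite{Q21} removed this bound for nonnegative solutions. The resulting Liouville theorem underlies the finer theory of blowup for \eqref{scalar}. All these proofs use the gradient structure of the equation, through the Gaussian-weighted energy of Giga and Kohn.

\medskip

No such structure is known for \eqref{PS}, and the published results are much more limited. When $\mu=1$, Andreucci, Herrero and Vel\'azquez \cite{AHV} obtained the Type I estimate under a condition of Fujita type (see \cite{EH,FS}), which for $p=q$ stops at $p=1+2/N$. Other cases concern radial or time-monotone solutions \cite{CM,Deng}. Liouville theorems for ancient solutions were proved in \cite{AHV} and by Zaag \cite{Z01}, for $\mu=1$, under a Type I bound, and for $|p-q|$ small. They are perturbations of the scalar case. For arbitrary $\mu$, Mahmoudi, Souplet and Tayachi \cite{MST}, extending \cite{S09b}, proved single point blowup for radially decreasing solutions. Ghoul, Nguyen and Zaag \cite{GNZ} constructed a stable solution which blows up like \eqref{ODE} at one point, for all $p,q,\mu$, and found its profile. Their work leaves open whether \emph{every} solution blows up in the manner of \eqref{ODE}.

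The natural range for this question is the region below the critical hyperbola,
\begin{equation}\label{sub}
\frac1{p+1}+\frac1{q+1}>1-\frac2N.
\end{equation}
We answer it in this range, under the assumption
\begin{equation}\label{hyp}
\big(\,p\le2\ \text{ and }\ \mu\ge1\,\big)\qquad\text{or}\qquad\big(\,q\le2\ \text{ and }\ \mu\le1\,\big).
\end{equation}

\begin{theorem}[Classification of ancient solutions]\label{theo1}
Assume \eqref{sub} and \eqref{hyp}. Let $(u,v)$ be a solution of \eqref{PS} in $\RN\times(-\infty,0)$. Then either $u=v=0$, or there is $T\ge0$ such that
$$u(x,t)=\Gamma(T-t)^{-\alpha},\qquad v(x,t)=\gamma(T-t)^{-\beta}.$$
\end{theorem}

\begin{remark}\label{rem:range}
Condition \eqref{hyp} holds for all $\mu>0$ when $p,q\le2$. It holds for $\mu=1$ when $\min\{p,q\}\le2$. Now \eqref{sub} forces $p,q<2$ if $N\ge12$, and $\min\{p,q\}<2$ if $N\ge6$. So Theorem \ref{theo1} covers the whole subcritical range for all diffusivities if $N\ge12$, and for equal diffusivities if $N\ge6$. If $N\le3$, then \eqref{hyp} implies \eqref{sub}, and the other exponent may be arbitrarily large.
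\end{remark}

\begin{remark}
Condition \eqref{sub} is necessary, since positive steady states exist when it fails \cite{M93,SZ98}. We do not believe that \eqref{hyp} is necessary, but we have not been able to remove it. Some subcritical parameters with $N\le11$ therefore remain open. When $\mu=1$, these are the pairs with $p,q>2$ and $p\neq q$, which occur only for $N\le5$.
\end{remark}

\begin{remark}\label{rem:ell}
Theorem \ref{theo1} contains the nonexistence of positive steady states. We use this elliptic statement and do not reprove it; see Theorem \ref{theo:ell}. It is published for $N\le4$ and in large parts of the range \eqref{sub} for $N\ge5$. In the remaining cases it is the main result of the recent preprint \cite{OAI}. Independently of \cite{OAI}, our proof shows that, under \eqref{sub} and \eqref{hyp}, the conclusion of Theorem \ref{theo1} holds if and only if \eqref{PS} has no bounded positive steady state.
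\end{remark}

Theorem \ref{theo1} gives the following description of all blowup solutions.

\begin{theorem}[ODE behavior of blowup solutions]\label{theo2}
Assume \eqref{sub} and \eqref{hyp}. Let $(u,v)$ be a solution of \eqref{PS} with bounded initial data which blows up at time $T<\infty$. Then:

\noindent$(i)$ There is $C=C(N,p,q,\mu)$ such that, in $\RN\times(0,T)$,
$$u\le C\big(t^{-\alpha}+(T-t)^{-\alpha}\big),\qquad v\le C\big(t^{-\beta}+(T-t)^{-\beta}\big).$$
Moreover, $(T-t)^\alpha\|u(t)\|_{L^\infty}\to\Gamma$ and $(T-t)^\beta\|v(t)\|_{L^\infty}\to\gamma$ as $t\to T$.

\noindent$(ii)$ If $a$ is a blowup point, then, locally uniformly in $y\in\RN$ as $t\to T$,
$$(T-t)^\alpha u\big(a+y\sqrt{T-t},t\big)\to\Gamma,\qquad (T-t)^\beta v\big(a+y\sqrt{T-t},t\big)\to\gamma.$$

\noindent$(iii)$ For every $\ep>0$ there is $C_\ep$, depending on the solution, such that in $\RN\times[T/2,T)$,
$$|\partial_tu-v^p|\le\ep v^p+C_\ep,\qquad|\partial_tv-u^q|\le\ep u^q+C_\ep.$$
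\end{theorem}

\begin{remark}
By $(ii)$, the two components have the same blowup points. The constant state $(\Gamma,\gamma)$, around which the solution of \cite{GNZ} is built, is the only possible limit at a blowup point in similarity variables.
\end{remark}

The proof of Theorem \ref{theo1} does not use similarity variables. It has three parts.

\begin{itemize}
\item[(i)] \emph{A universal Type I bound.} The natural energy of \eqref{PS} has derivative $-(1+\mu)\int\partial_tu\,\partial_tv$, which has no sign. We add to it a function $S(\partial_tu,v)$, adapted to $\mu$, so that the sum decreases. In the terminology of Willems \cite{W}, $S$ is a storage function. This is the only point at which \eqref{hyp} is needed. We then exclude solutions defined for all times. The plan of playing the dissipation against the elliptic theorem is due to Quittner \cite{Q16,Q21}, and the passage to universal bounds is due to Pol\'a\v cik, Quittner and Souplet \cite{PQS1,PQS2}.

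\item[(ii)] \emph{Ancient solutions increase in time.} This is the main step, and it replaces the Giga--Kohn formula and the accompanying Pohozaev identity. We bound the negative part of $\partial_tu$ at any time by a quantity with the scaling of the energy at an earlier time. For subcritical exponents, this quantity tends to $0$ as the earlier time tends to $-\infty$. The bound comes from comparing $u$ with a minorant which increases in time and solves an obstacle problem.

\item[(iii)] \emph{Increasing ancient solutions are convex in space}, hence constant in space. We apply the strong maximum principle at an extremum of $\partial_e^2u/\partial_tu$. This idea is borrowed from the convexity estimate for mean convex flows of White \cite{White} and Haslhofer and Kleiner \cite{HK}. It replaces the spectral analysis of \cite{MZ98,Z01}.
\end{itemize}

The remaining sections are arranged as follows.

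\noindent- Section \ref{sec:formal} presents the mechanism of (i) and (ii) in model cases.

\noindent- Section \ref{sec:formu} fixes the notation and constructs $S$.

\noindent- Section \ref{sec:main} proves Theorem \ref{theo1} from two propositions.

\noindent- Section \ref{sec:tech} proves these propositions.

\noindent- Section \ref{sec:blow} deduces Theorem \ref{theo2}.

\section{The formal mechanism.}\label{sec:formal}

This section is heuristic and is not used in the proofs. We ignore all questions of convergence at spatial infinity.

Consider first an ancient solution of \eqref{scalar}, and the energy $E_0(u)=\int\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}$. Fix $t_0$ and set $U(t)=\max\{u(t),u(t_0)\}$. Since $u(t_0)$ does not depend on $t$,
$$\frac d{dt}E_0(U)=-\int(\partial_tU)^2.$$
For subcritical $p$, a function which lives at a large scale carries little energy. So we expect $E_0(U(t))\to E_0(u(t_0))$ as $t\to-\infty$. But $E_0(U(t_0))$ has this same value. Hence $\partial_tU=0$, that is, $u(t)\le u(t_0)$ for $t\le t_0$. No Gaussian weight has been used.

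For the system, write $\phi=\partial_tu$ and $\psi=\partial_tv$. Then
$$\frac d{dt}\int\Big(\mu\nabla u\cdot\nabla v-\frac{\mu v^{p+1}}{p+1}-\frac{u^{q+1}}{q+1}\Big)=-(1+\mu)\int\phi\psi .$$
Take $p=2$ and $\mu=1$, and put $X=\phi/(2v)$. From $\partial_t\phi=\Delta\phi+2v\psi$ and $\partial_tv=\Delta v+u^q$ we get
\begin{equation}\label{model}
\frac d{dt}\int\frac{\phi^2}{4v}=\int\phi\psi-\int\big(2v|\nabla X|^2+X^2u^q\big).
\end{equation}
So $\int\phi\psi$ is nonnegative up to a time derivative.

Truncating $u$ and $v$ as in the scalar case destroys this structure. Instead we look for a function $w$, defined for $t\le t_0$, such that
$$w\le u,\qquad w(t_0)=u(t_0),\qquad \sigma:=\partial_t(\partial_t-\Delta)w\ge0,\qquad\sigma\,(u-w)=0.$$
Then $w$ increases in time. The function $\zeta=\partial_t(u-w)$ vanishes on the contact set and solves the same equation as $\phi$ elsewhere. Hence \eqref{model} remains true with $\zeta$ in place of $\phi$. Testing the equation for $v$ with $\zeta$ then bounds $\zeta(t_0)$, and with it the negative part of $\phi(t_0)$, by the energy in the remote past.

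\section{Setting of the problem.}\label{sec:formu}

Exchanging $u$ and $v$ and dilating $x$ by $\sqrt\mu$ turns $(p,q,\mu)$ into $(q,p,1/\mu)$. So in Sections \ref{sec:formu}--\ref{sec:tech} we assume
$$1<p\le2,\qquad\mu\ge1.$$
We write $s_\pm=\max\{\pm s,0\}$, $B_r=\{|x|<r\}$, and
$$\phi=\partial_tu,\qquad\psi=\partial_tv,\qquad f(v)=v^p,\qquad F^*(\ell)=\frac p{p+1}\,\ell_+^{1+1/p}.$$
Note that $p\beta=\alpha+1$ and $q\alpha=\beta+1$. Set
\begin{equation}\label{mdelta}
m=2\alpha+2\beta+4,\qquad\delta=m-N-2 .
\end{equation}
Since $\alpha+\beta+1=\frac{(p+1)(q+1)}{pq-1}$, condition \eqref{sub} says exactly that $\delta>0$. The system is invariant under
\begin{equation}\label{scaling}
(u,v)\mapsto\big(r^{2\alpha}u(rx,r^2t),\ r^{2\beta}v(rx,r^2t)\big),\qquad r>0,
\end{equation}
and the following function scales as an inverse length:
$$M=u^{\frac1{2\alpha}}+v^{\frac1{2\beta}}+|\nabla u|^{\frac1{2\alpha+1}}+|\nabla v|^{\frac1{2\beta+1}}+|\phi|^{\frac1{2\alpha+2}}+|\psi|^{\frac1{2\beta+2}} .$$

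We use freely the comparison principle for cooperative systems and the parabolic $L^r$ and Schauder estimates; see \cite{QS}. In particular, a locally bounded family of solutions is relatively compact in $C^{2,1}_{loc}$, and positive solutions are smooth. A solution in $\RN\times(-\infty,T)$ which is bounded for $t\le T'$, for each $T'<T$, is either zero or positive in both components. Indeed, if one component vanishes at a point, then both vanish at all earlier times by the strong maximum principle, and at all later times by uniqueness.

The elliptic input is the following.

\begin{theorem}[Lane--Emden theorem]\label{theo:ell}
If $p,q>1$ satisfy \eqref{sub}, the system $-\Delta u=v^p$, $-\Delta v=u^q$ has no bounded positive classical solution in $\RN$.
\end{theorem}

For $N\le2$ this holds because positive superharmonic functions are constant. See \cite{SZ96} for $N=3$, \cite{S09a} for $N=4$, \cite{dFF} for $p,q<\frac{N+2}{N-2}$, and \cite{OAI} for the general case. Multiplying $u$ and $v$ by constants, we see that \eqref{PS} has no bounded positive steady state for any $\mu$.

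\medskip

We now construct the correction to the energy. Put $k=\mu/(1+\mu)$. We call a number $\kappa$ \emph{admissible} if
$$\kappa=1-\frac1\mu,\qquad\text{or}\qquad\mu=1\ \text{ and }\ 0<\kappa\le\frac12 .$$
In both cases $\frac1{2\mu}\le1-\kappa\le\frac1\mu$. For $v>0$, $\chi\le kv$ and $\zeta\in\Rb$, define
\begin{equation}\label{defS}
P(\chi,v)=\int_0^\chi f'(v-\kappa s)\,ds,\qquad S(\zeta,v)=\max_{\chi\le kv}\Big\{\chi\zeta-\int_0^\chi P(s,v)\,ds\Big\}.
\end{equation}
The function $P(\cdot,v)$ is increasing and unbounded below, so the maximum is attained at a single point $X=X(\zeta,v)$. For $v\ge0$ we also set
\begin{equation}\label{defB}
\Bc(\zeta,v)=F^*(f(v)-\zeta)-F^*(f(v))+v\zeta .
\end{equation}
This function is continuous. On $\{\zeta\le0\}$ it is decreasing in $\zeta$ and vanishes only at $\zeta=0$.

\begin{lemma}[Properties of $S$]\label{lem:S}
Let $\kappa$ be admissible. The function $S$ is nonnegative, $C^1$, and convex in $\zeta$, with $\partial_\zeta S=X$. Define $D=D(\zeta,v)$ by
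\begin{equation}\label{defD}
f'(v)X+\partial_vS=\zeta-D.
\end{equation}
Then $X$ and $D$ are locally Lipschitz and vanish at $\zeta=0$, and $X$ has the sign of $\zeta$. Moreover:

\noindent$(i)$ With $C,c>0$ depending only on $p$ and $\mu$,
$$|X|\le C\frac{|\zeta|}{f'(v)},\qquad D\ge c\,\frac{\zeta^2}{v^p+|\zeta|}.$$

\noindent$(ii)$ If $\kappa>0$, then $S\le C_\kappa(|\zeta|^{1+1/p}+v^{p+1})$ and $D+|\partial_vS|\le C_\kappa|\zeta|$.

\noindent$(iii)$ If $\zeta\le0$, then $\Bc(\zeta,v)\le S(\zeta,v)\le\zeta^2/(2f'(v))$.

\noindent$(iv)$ Let $\zeta(x)$ and $v(x)$ be locally bounded $H^1_{loc}$ functions, with $v$ locally bounded away from $0$. Then, almost everywhere,
$$\nabla\big[X(\zeta,v)\big]\cdot\nabla\zeta-\mu\nabla\big[D(\zeta,v)\big]\cdot\nabla v\ge-e_\kappa|\nabla v|^2,$$
where $e_\kappa=0$ if $\kappa=1-1/\mu$, and $e_\kappa=(\kappa|\zeta|)^{1-1/p}$ otherwise.
\end{lemma}

\begin{proof}
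Let
$$W(\chi,v)=\partial_v\int_0^\chi P(s,v)\,ds=\int_0^\chi(\chi-s)f''(v-\kappa s)\,ds .$$
Since $f''>0$ and $f'''\le0$, we have $W\ge0$ and $\partial_vW\le0$. Also $\partial_\chi W=\partial_vP$, and an integration by parts gives
\begin{equation}\label{kW}
\kappa W=f'(v)\chi-P .
\end{equation}
Put $b=P(k,1)$, so that $P(kv,v)=bv^p$ and $b\ge1-(1-k)^p\ge k$. There are two regions.

\smallskip
\noindent\emph{Region I: $\zeta\le bv^p$.} Here $P(X,v)=\zeta$ and $\partial_vS=-W(X,v)$. By \eqref{kW},
$$D=(1-\kappa)W(X,v).$$

\noindent\emph{Region II: $\zeta\ge bv^p$.} Here $X=kv$ and $\partial_vS=k(\zeta-bv^p)-W(kv,v)$. By \eqref{kW},
$$D=(1-\kappa)W(kv,v)+(1-k)(\zeta-bv^p)=(1-k)\zeta-c_1v^p,$$
where $c_1=(1-k)b-(1-\kappa)W(k,1)$.

\smallskip
The formulas agree on the common boundary, which gives the regularity statements. We claim that $c_1\ge0$. Since $f''(r)\le f'(r)/r$ and $k-s\le k(1-\kappa s)$ for $s\geq 0$, we have $W(k,1)\le kb$. The claim follows from $(1-\kappa)k\le k/\mu=1-k$.

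$(i)$--$(iii)$ If $\zeta\le0$, then
\begin{equation}\label{neg}
|\zeta|=\int_0^{|X|}f'(v+\kappa s)\,ds\ge\max\big\{f'(v)|X|,\ \kappa^{p-1}|X|^p\big\}.
\end{equation}
If $\zeta\ge0$, then $0\le X\le v$ and $\zeta\ge f'((1-k)v)X$. This proves the bound on $X$, and the bound on $S$ in $(ii)$, because $0\le S\le X\zeta$. The bound on $D$ in $(ii)$ follows from \eqref{kW} in Region I and from $c_1\ge0$ in Region II. The bound on $\partial_vS$ then follows from \eqref{defD}.

In Region I, let $\hat v=v+\kappa X_-$, so that $\hat v^p=v^p+\kappa\zeta_-$. Then $W\ge\frac12f''(\hat v)X^2$ and $|\zeta|\le f'(\hat v)|X|$. Hence $W\ge\frac{p-1}{2p}\zeta^2/\hat v^p$. In Region II this gives
$$D\ge(1-\kappa)\frac{p-1}{2p}\,b^2v^p+(1-k)(\zeta-bv^p)\ge c\,\zeta.$$
So $(i)$ holds.

For $\zeta\le0$, the number $X_1=\partial_\zeta\Bc=v-(f(v)-\zeta)^{1/p}\le0$ satisfies the equality in \eqref{neg} with $\kappa$ replaced by $1$. Thus $|X_1|\le|X|\le|\zeta|/f'(v)$, and $(iii)$ follows by integration.

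$(iv)$ The chain rule applies almost everywhere in each region. In Region II, the left side equals
$$\big(k-\mu(1-k)\big)\nabla\zeta\cdot\nabla v+\mu c_1f'(v)|\nabla v|^2=\mu c_1f'(v)|\nabla v|^2\ge0 .$$
In Region I, with $\nu=\mu(1-\kappa)$, it equals
$$\partial_\chi P\,|\nabla X|^2+(1-\nu)\,\partial_vP\,\nabla X\cdot\nabla v-\nu\,\partial_vW\,|\nabla v|^2 .$$
If $\kappa=1-1/\mu$, then $\nu=1$ and this is nonnegative. Otherwise $\mu=1$ and $1-\nu=\kappa$. Put $v_*=v-\kappa X\ge\frac34v$. Then
$$\partial_\chi P=f'(v_*),\qquad\kappa\,\partial_vP=f'(v)-f'(v_*),\qquad\kappa\zeta=f(v)-f(v_*),$$
and $|f'(v)-f'(v_*)|\le f'(v_*)$. Completing the square, we obtain $(iv)$ from
$$\frac{(f'(v)-f'(v_*))^2}{4f'(v_*)}\le\frac14|f'(v)-f'(v_*)|\le\frac p4\,|f(v)-f(v_*)|^{1-1/p}\le(\kappa|\zeta|)^{1-1/p}.\qedhere$$
\end{proof}

\section{Proof of the Liouville theorem assuming two technical results.}\label{sec:main}

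The two results below are proved in Section \ref{sec:tech}.

\begin{proposition}[Universal bound]\label{prop:univ}
Assume \eqref{sub}. There is $C=C(N,p,q,\mu)$ such that every solution of \eqref{PS} in $\RN\times(T_1,T_2)$, with $-\infty\le T_1<T_2\le\infty$, satisfies
$$M(x,t)\le C\big((t-T_1)^{-1/2}+(T_2-t)^{-1/2}\big).$$
\end{proposition}

The second result needs no condition on $N$, and almost none on the second nonlinearity. We use this freedom to localize.

\begin{proposition}[Estimate on the negative part of $\partial_tu$]\label{prop:neg}
Let $\kappa=1-1/\mu$ and let $\Omega$ be a ball. Let $h\in C(\overline\Omega)$, and let $g:\overline\Omega\times\Rb\to[0,\infty)$ be continuous and nondecreasing in its second variable. Suppose that $u$, $\phi=\partial_tu$ and $v$ belong to $C^{2,1}(\overline\Omega\times[0,T])$ and satisfy
$$\partial_tu=\Delta u+v^p+h(x),\qquad\partial_tv=\mu\Delta v+g(x,u),$$
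with $v>0$ in $\Omega\times(0,T]$ and $\phi=v=0$ on $\partial\Omega\times[0,T]$. Then
$$\int_\Omega\Bc(-\phi_-,v)\Big|_{t=T}\le(1+\mu)\liminf_{\ep\to0^+}\int_\Omega S(-\phi_-,v+\ep)\Big|_{t=0}+\mu\int_\Omega\big(v^{p+1}+v\phi_-\big)\Big|_{t=0}.$$
\end{proposition}

For the rest of this section assume \eqref{sub}, and let $\Ac$ be the set of all ancient solutions. By Proposition \ref{prop:univ} and interior estimates, every $(u,v)\in\Ac$ satisfies
\begin{equation}\label{typeI}
\begin{aligned}
|t|^\alpha u+|t|^{\alpha+\frac12}|\nabla u|+|t|^{\alpha+1}\big(|\nabla^2u|+|\phi|\big)&\le C,\\
|t|^\beta v+|t|^{\beta+\frac12}|\nabla v|+|t|^{\beta+1}\big(|\nabla^2v|+|\psi|\big)&\le C,
\end{aligned}
\end{equation}
with a universal constant. So $\Ac$ is compact in $C^{2,1}_{loc}$, and its nonzero elements are positive and smooth. It is invariant under \eqref{scaling} and under translations in $x$. These symmetries take any point to $(0,-1)$.

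\begin{lemma}[Monotonicity in time]\label{lem:mono}
Every nonzero $(u,v)\in\Ac$ satisfies $\phi>0$ and $\psi>0$.
\end{lemma}

\begin{proof}
The main point is to show that $\phi(0,-1)\ge0$. We approximate $(u,v)$ by solutions in large balls and apply Proposition \ref{prop:neg}. Constants below do not depend on the large parameter $R$.

\smallskip
\noindent\emph{Step 1: A localized problem.} Let
$$t_1=-R^2,\qquad\theta=\frac\delta{2N},\qquad L=R^{1+\theta},\qquad\Omega=B_{3L}.$$
Choose $\eta\in C_c^\infty(B_{2L})$ with $0\le\eta\le1$, $\eta=1$ on $B_L$, and $|\nabla^j\eta|\le CL^{-j}$ for $j=1,2$. Set
$$h=\eta\,\phi(t_1)-\Delta\big(\eta\, u(t_1)\big)-\big(\eta\, v(t_1)\big)^p,\qquad\omega(x)=\exp\Big(\sqrt{1+|x|^2/R^2}-\frac LR\Big).$$
Then $\omega\ge1$ for $|x|\ge L$, and $0\le\Delta\omega\le(N+1)R^{-2}\omega$. The function $h$ is $C^1$ and vanishes unless $L\le|x|\le2L$. By \eqref{typeI}, $|h|\le C_1R^{-2\alpha-2}\omega$ for some constant $C_1$. Put
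$$H=C_1R^{-2\alpha}e^{(N+2)(t-t_1)/R^2}\omega,\qquad\Theta=C_1e^{N+2}R^{-2\alpha}\omega .$$
Then $(\partial_t-\Delta)H\ge|h|$ and $H\le\Theta$ for $t_1\le t\le0$. Let $(\tilde u,\tilde v)$ solve
\begin{equation}\label{local}
\partial_t\tilde u=\Delta\tilde u+\tilde v^p+h,\qquad\partial_t\tilde v=\mu\Delta\tilde v+(\tilde u-\Theta)_+^q\qquad\text{in }\Omega,
\end{equation}
with zero boundary values and $(\tilde u,\tilde v)(t_1)=\eta\,(u,v)(t_1)$. The pair $(u+H,v)$ is a supersolution of this problem and $(-H,0)$ is a subsolution. So $(\tilde u,\tilde v)$ exists on $[t_1,-1]$, and
$$-H\le\tilde u\le u+H,\qquad0\le\tilde v\le v.$$
Also $\tilde v>0$ in $\Omega$ for $t>t_1$.

The initial data and $h$ vanish near $\partial\Omega$, so the Schauder estimates hold up to the boundary. By the choice of $h$, the function $\tilde\phi=\partial_t\tilde u$ solves
$$\partial_t\tilde\phi-\Delta\tilde\phi=f'(\tilde v)\,\partial_t\tilde v,\qquad\tilde\phi|_{\partial\Omega}=0,\qquad\tilde\phi(t_1)=\eta\,\phi(t_1).$$
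The right side is H\"older continuous and vanishes on $\partial\Omega$. Hence $\tilde\phi\in C^{2,1}(\overline\Omega\times[t_1,-1])$, and Proposition \ref{prop:neg} applies to \eqref{local} on $[t_1,-1]$.

\smallskip
\noindent\emph{Step 2: Convergence as $R\to\infty$.} The functions $d_1=u-\tilde u+\Theta$ and $d_2=v-\tilde v$ are nonnegative. By convexity of the powers and \eqref{typeI},
$$(\partial_t-\Delta)d_1\le C|t|^{\beta-\alpha-1}d_2+|h|,\qquad(\partial_t-\mu\Delta)d_2\le C|t|^{\alpha-\beta-1}d_1 .$$
On the parabolic boundary, $d_1\le C|t|^{-\alpha}\omega$ and $d_2\le C|t|^{-\beta}\omega$. Since $R^{-2}\le|t|^{-1}$, the pair
$$C_2\,\big(R^2/|t|\big)^A\,\omega\,\big(|t|^{-\alpha},\,|t|^{-\beta}\big)$$
is a supersolution of this linear problem if the constants $A$ and $C_2$ are large. Therefore
$$d_1+d_2+\Theta\le CR^{2A}e^{-R^\theta}\qquad\text{in }B_2\times[-2,-1].$$
As $h=0$ in $B_2$, interior estimates show that $(\tilde\phi,\tilde v)\to(\phi,v)$ uniformly in $B_1$ at $t=-1$.

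\smallskip
\noindent\emph{Step 3: The initial terms.} Note that $2(\alpha+\beta+1)=N+\delta$. By \eqref{typeI},
$$v^{p+1}+v|\phi|+|\phi|^{1+1/p}\le CR^{-N-\delta}\qquad\text{at }t=t_1.$$
We claim that, for all sufficiently small $\ep>0$,
\begin{equation}\label{init}
S(-\tilde\phi_-,\tilde v+\ep)\le CR^{-N-\delta}\qquad\text{at }t=t_1 .
\end{equation}
If $\mu>1$, this follows from Lemma \ref{lem:S}$(ii)$. If $\mu=1$, consider $Z=\phi^2/f'(v+\ep)$. Since $f'$ is positive, increasing and concave, $Z$ is a convex function of $(\phi,v)$ which is nonincreasing in $v$. Hence
$$(\partial_t-\Delta)Z\le2\phi\psi\,\frac{f'(v)}{f'(v+\ep)}\le C|t|^{-\alpha-\beta-2}.$$
For fixed $\ep$, $Z\to0$ uniformly as $t\to-\infty$. The maximum principle gives $Z\le C|t|^{-\alpha-\beta-1}$, with $C$ independent of $\ep$. So $\phi^2/f'(v)\le CR^{-N-\delta}$ at $t=t_1$. Now \eqref{init} follows from Lemma \ref{lem:S}$(iii)$, because $(\eta\phi)^2/f'(\eta v+\ep)\le\phi^2/f'(v)$.

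\smallskip
\noindent\emph{Step 4: Conclusion.} Proposition \ref{prop:neg} gives
$$\int_{B_1}\Bc(-\tilde\phi_-,\tilde v)\Big|_{t=-1}\le CL^NR^{-N-\delta}=CR^{-\delta/2}.$$
Letting $R\to\infty$, we find $\phi(0,-1)\ge0$. By the symmetries of $\Ac$, $\phi\ge0$ everywhere. Then $(\partial_t-\mu\Delta)\psi=qu^{q-1}\phi\ge0$, and $\psi\to0$ uniformly as $t\to-\infty$. So $\psi\ge0$.

If $\phi$ or $\psi$ vanished at a point, it would vanish at all earlier times by the strong maximum principle. This is impossible, since $u$ and $v$ are positive and tend to $0$ as $t\to-\infty$.
\end{proof}

\begin{lemma}[Convexity in space]\label{lem:conv}
For every $(u,v)\in\Ac$ and every unit vector $e$, we have $\partial_e^2u\ge0$ and $\partial_e^2v\ge0$.
\end{lemma}

\begin{proof}
Let $\Ac_*$ be the set of $(u,v)\in\Ac$ with $\max\{pv^{p-1},qu^{q-1}\}\ge1$ at $(0,-1)$. It is compact and does not contain $0$. It contains $(\bar u_0,\bar v_0)$, since $p\gamma^{p-1}\cdot q\Gamma^{q-1}=(\alpha+1)(\beta+1)>1$. By Lemma \ref{lem:mono}, the maximum
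$$\lambda=\max_{\Ac_*}\ \max\Big\{-\frac{\partial_e^2u}{\phi},\,-\frac{\partial_e^2v}{\psi}\Big\}(0,-1)$$
is finite, nonnegative and attained. For $(u,v)\in\Ac$ set
$$Y_1=\partial_e^2u+\lambda\phi,\qquad Y_2=\partial_e^2v+\lambda\psi.$$
For nonzero solutions,
\begin{equation}\label{eqY}
\begin{aligned}
(\partial_t-\Delta)Y_1&=pv^{p-1}Y_2+p(p-1)v^{p-2}(\partial_ev)^2,\\
(\partial_t-\mu\Delta)Y_2&=qu^{q-1}Y_1+q(q-1)u^{q-2}(\partial_eu)^2 .
\end{aligned}
\end{equation}

We first show that $Y_1,Y_2\ge0$. Let $\vartheta$ be the maximum over $\Ac$ of $\max\{-Y_1,-Y_2\}(0,-1)$. By the symmetries of $\Ac$, all its elements satisfy
$$Y_1\ge-\vartheta|t|^{-\alpha-1},\qquad Y_2\ge-\vartheta|t|^{-\beta-1}.$$
Suppose that $\vartheta>0$, and take an element at which it is attained, say with $Y_1(0,-1)=-\vartheta$. The case of $Y_2$ is the same. This element is nonzero. By the definition of $\lambda$ it is not in $\Ac_*$, so $pv^{p-1}<1$ at $(0,-1)$. The function $Y_1+\vartheta|t|^{-\alpha-1}$ has a minimum at this point, and there
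$$0\ge(\partial_t-\Delta)\big(Y_1+\vartheta|t|^{-\alpha-1}\big)\ge-\vartheta+(\alpha+1)\vartheta>0 .$$
This contradiction shows that $Y_1,Y_2\ge0$.

Now take an element of $\Ac_*$ at which $\lambda$ is attained, say with $Y_1(0,-1)=0$. Again the other case is the same. By \eqref{eqY} and the strong maximum principle, $Y_1=0$ for $t\le-1$. Both terms on the right of the first equation in \eqref{eqY} are nonnegative, so $Y_2=0$ and $\partial_ev=0$ for $t\le-1$. Thus $\lambda\psi=0$, and $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Let $(u,v)\in\Ac$ be nonzero. By Lemma \ref{lem:conv} and \eqref{typeI}, $u(t)$ and $v(t)$ are bounded convex functions on $\RN$. So they are constant in $x$, and $u'=v^p$, $v'=u^q$. The quantity $\frac{v^{p+1}}{p+1}-\frac{u^{q+1}}{q+1}$ is conserved and tends to $0$ as $t\to-\infty$, hence it vanishes. The system reduces to $u'=\alpha\Gamma^{-1/\alpha}u^{1+1/\alpha}$. Its positive solutions on $(-\infty,0)$ are the functions $\bar u_T$ with $T\ge0$, and then $v=\bar v_T$.
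\end{proof}

\section{Proofs of the two technical results.}\label{sec:tech}

\subsection{The universal bound.}
We prove Proposition \ref{prop:univ}. For points $\bx=(x,t)$ we use the distance $d(\bx,\bx')=|x-x'|+|t-t'|^{1/2}$. Its closed balls $Q(\bx,r)$ have measure $c_Nr^{N+2}$. For a positive solution set
$$\Nc=\frac{u^q\phi^2}{v^p+|\phi|}.$$
This function scales like $M^m$, and $\Nc\le u^q|\phi|\le M^m$. The next lemma is a converse in an averaged sense. It is the only place where Theorem \ref{theo:ell} is used.

\begin{lemma}[The dissipation controls the solution]\label{lem:diss}
Assume \eqref{sub}. For $R\ge1$ let
$$\rho=\exp\Big(-\sqrt{1+|x|^2/R^2}-\sqrt{1+t^2/R^4}\Big).$$
There is $C_0=C_0(N,p,q,\mu)$ such that every positive solution in $\RN\times\Rb$ with $M$ bounded satisfies
$$\iint\rho M^m\le C_0\iint\rho\,\Nc+C_0R^{-\delta}.$$
\end{lemma}

\begin{proof}
We first claim that there are $K,c_0>0$ with the following property. If a positive solution satisfies $M(0,0)=1$ and $M\le2$ in $Q(0,K)$, then $\Nc\ge c_0$ on a subset of $Q(0,K)$ of measure at least $c_0$.

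If not, take counterexamples with $K=n$ and $c_0=1/n$. A subsequence converges in $C^{2,1}_{loc}$ to a bounded solution in $\RN\times\Rb$ with $M(0,0)=1$. This solution is positive and has $\Nc\equiv0$. So $u$ does not depend on $t$, and neither does $v^p=-\Delta u$. This contradicts Theorem \ref{theo:ell} and proves the claim.

For $j\ge0$ let $\lambda_j=2^j/R$ and $E_j=\{\lambda_j\le M<2\lambda_j\}$. Let $\bx\in E_j$. Lemma \ref{lem:doubling} provides a point $\bx'$ with $M':=M(\bx')\ge\lambda_j$, such that $M\le2M'$ in $Q(\bx',K/M')$, and this ball lies in $Q(\bx,3K/\lambda_j)$. We rescale by $M'$ and apply the claim. We find a subset of this ball, of measure at least $c_0M'^{-N-2}$, on which $\Nc\ge c_0M'^m$. On this subset,
$$\Nc M^{-\delta}\ge2^{-\delta}c_0M'^{N+2},\qquad M\ge\Nc^{1/m}\ge c\lambda_j,\qquad\text{where }c=c_0^{1/m}.$$
Also $\rho(\bx)\le C\rho(\by)$ whenever $d(\bx,\by)\le3KR$. Therefore
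$$\rho(\bx)\le C\iint_{Q(\bx,3K/\lambda_j)}\rho\,\Nc M^{-\delta}\,\mathbf 1_{\{M\ge c\lambda_j\}}\qquad\text{for all }\bx\in E_j .$$
We multiply by $(2\lambda_j)^m$ and integrate over $E_j$. By Fubini's theorem and \eqref{mdelta},
$$\iint_{E_j}\rho M^m\le C\lambda_j^\delta\iint\rho\,\Nc M^{-\delta}\,\mathbf 1_{\{M\ge c\lambda_j\}} .$$
Since $\delta>0$, we have $\sum_j\lambda_j^\delta\mathbf 1_{\{M\ge c\lambda_j\}}\le CM^\delta$. So the sum over $j$ is at most $C\iint\rho\,\Nc$. The remaining set $\{M<1/R\}$ contributes at most $CR^{N+2-m}=CR^{-\delta}$.
\end{proof}

\begin{lemma}[No solutions defined for all times]\label{lem:entire}
Assume \eqref{sub}. A solution in $\RN\times\Rb$ with $M$ bounded is zero.
\end{lemma}

\begin{proof}
Suppose that it is nonzero, hence positive and smooth. Let $\kappa>0$ be admissible, and evaluate $S$, $X$, $D$ at $(\phi,v)$. Since $\partial_t\phi=\Delta\phi+f'(v)\psi$, identity \eqref{defD} gives
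$$\partial_tS=X\Delta\phi+(\phi-D)\psi=\phi\psi+X\Delta\phi-\mu D\Delta v-Du^q .$$
We use $X\nabla\phi=\nabla S-(\partial_vS)\nabla v$ and Lemma \ref{lem:S}$(iv)$. In the sense of distributions,
$$\partial_tS+Du^q\le\phi\psi+\Delta S-\dv\big((\partial_vS+\mu D)\nabla v\big)+e_\kappa|\nabla v|^2 .$$
On the other hand, the energy density $E=\mu\nabla u\cdot\nabla v-\frac{\mu v^{p+1}}{p+1}-\frac{u^{q+1}}{q+1}$ satisfies
$$\partial_tE=\mu\dv(\phi\nabla v+\psi\nabla u)-(1+\mu)\phi\psi .$$
The terms $\phi\psi$ cancel in $E+(1+\mu)S$. By Lemma \ref{lem:S}$(i)$,
\begin{equation}\label{lyap}
\partial_t\big(E+(1+\mu)S\big)+c\,\Nc\le(1+\mu)\Delta S+\dv\mathcal J+(1+\mu)e_\kappa|\nabla v|^2,
\end{equation}
where $c>0$ does not depend on $\kappa$, and
$$\mathcal J=\mu(\phi\nabla v+\psi\nabla u)-(1+\mu)(\partial_vS+\mu D)\nabla v.$$
By Lemma \ref{lem:S}$(ii)$ and the definition of $M$,
$$|E|+S\le C_\kappa M^{m-2},\qquad|\mathcal J|\le C_\kappa M^{m-1}.$$
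If $\mu>1$, we take $\kappa=1-1/\mu$, and $e_\kappa=0$. If $\mu=1$, then $e_\kappa|\nabla v|^2\le\kappa^{1-1/p}M^m$, and we fix $\kappa>0$ so small that $2\kappa^{1-1/p}\le c/(4C_0)$.

All these densities are bounded, so we may test \eqref{lyap} with $\rho$. Since $|\nabla\rho|\le\rho/R$ and $|\partial_t\rho|+|\Delta\rho|\le C\rho/R^2$, Young's inequality gives
$$\iint\rho\,\Nc\le\frac1{4C_0}\iint\rho M^m+C\iint\rho\Big(\frac{M^{m-1}}R+\frac{M^{m-2}}{R^2}\Big)\le\frac1{2C_0}\iint\rho M^m+CR^{-\delta}.$$
The integral $\iint\rho M^m$ is finite. By Lemma \ref{lem:diss}, it is at most $CR^{-\delta}$. Letting $R\to\infty$ gives $M\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:univ}]
If the estimate fails, there are solutions in strips $\mathcal O_n$, with associated functions $M_n$, and points $\bx_n$ with $M_n(\bx_n)>0$ and $M_n(\bx_n)\dist(\bx_n,\partial\mathcal O_n)>2n$. We apply Lemma \ref{lem:doubling} with $K=n$, translate, and rescale by \eqref{scaling}. This gives solutions with $M(0,0)=1$ and $M\le2$ in $Q(0,n)$. A subsequence converges in $C^{2,1}_{loc}$ to a solution in $\RN\times\Rb$ which contradicts Lemma \ref{lem:entire}.
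\end{proof}

\subsection{The negative part of the time derivative.}
We prove Proposition \ref{prop:neg}. The obstacle problem of Section \ref{sec:formal} is solved after discretizing time, so that all sign conditions hold pointwise.

\begin{proof}[Proof of Proposition \ref{prop:neg}]
Let $J$ be a large integer and $\tau=T/J$. A superscript $n$ on $u$, $v$, $\phi$, $\psi$ denotes the value at time $n\tau$, and $f^n=f(v^n)$. Sums run over $1\le n\le J$ and integrals are over $\Omega$. Constants do not depend on $\tau$ or $\ep$. The symbol $o(1)$ denotes quantities which tend to $0$ as $\tau\to0$, uniformly in $n$ and $x$, for fixed $\ep$. We omit $x$ in $g(x,u)$.

\smallskip
\noindent\emph{Step 1: The obstacle problem.} For $z=(z^0,\dots,z^{J-1})\in H_0^1(\Omega)^J$ put
$$z^J=0,\qquad\zeta^0=-\phi_-^0,\qquad\zeta^n=\frac{z^n-z^{n-1}}\tau\quad(1\le n\le J).$$
Define $\sigma^n\in H^{-1}(\Omega)$ by
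\begin{equation}\label{scheme}
\zeta^n-\zeta^{n-1}-\tau\Delta\zeta^n=f^n-f^{n-1}-\tau\sigma^n,\qquad1\le n\le J .
\end{equation}
The map $z\mapsto\sigma$ is affine and continuous. Its linear part $z\mapsto\sigma_0$ is obtained by replacing $\zeta^0$ and all $f^n$ by $0$. Summation by parts, with $z^J=0$, gives
$$\tau\sum\langle\sigma_0^n,z^{n-1}\rangle=\tau\sum\|\zeta^n\|_{L^2}^2+\frac12\|\nabla z^0\|_{L^2}^2+\frac12\sum\|\nabla(z^n-z^{n-1})\|_{L^2}^2 .$$
So the linear part is coercive on $H_0^1(\Omega)^J$.

The Lions--Stampacchia theorem \cite{LS} solves variational inequalities on closed convex sets for bounded coercive bilinear forms, symmetric or not. We apply it on the cone of nonnegative $z$. It gives $z$ such that, for $1\le n\le J$,
\begin{equation}\label{compl}
z^{n-1}\ge0,\qquad\sigma^n\ge0,\qquad\langle\sigma^n,z^{n-1}\rangle=0 .
\end{equation}
By \eqref{scheme},
$$\tau\sigma^n=-\Delta z^{n-1}+\big(\Delta z^n+f^n-f^{n-1}-\zeta^n+\zeta^{n-1}\big).$$
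If $z^n\in H^2$, then $z^{n-1}$ solves the obstacle problem for $-\Delta$ with zero obstacle and an $L^2$ source. Such solutions belong to $H^2$ \cite{BS}. By descending induction from $z^J=0$, all $z^n$ are in $H^2$ and all $\sigma^n$ are in $L^2$.

Almost everywhere on $\{\sigma^n>0\}$ we have $z^{n-1}=0$, and therefore
\begin{equation}\label{signs}
\zeta^n\ge0,\qquad\zeta^{n-1}\le0,\qquad\Delta z^{n-1}=0 .
\end{equation}
For $n=1$, the middle inequality holds by the choice of $\zeta^0$. Note also that $\zeta^J=-z^{J-1}/\tau\le0$.

\smallskip
\noindent\emph{Step 2: Uniform bounds.} Since $\partial_t\phi-\Delta\phi=\partial_tf(v)$ and $\phi\in C^{2,1}$,
$$\phi^n-\phi^{n-1}-\tau\Delta\phi^n=f^n-f^{n-1}+\tau\,o(1).$$
We subtract this from \eqref{scheme} and use $\sigma^n\ge0$ and $\zeta^0\le\phi^0$. The maximum principle for $1-\tau\Delta$ gives $\zeta^n\le\phi^n+o(1)$.

By \eqref{signs}, $\sigma^n=0$ almost everywhere on $\{\zeta^n<0\}$. Testing \eqref{scheme} with $(\zeta^n+c_n)_-$, where $c_n=\|\zeta^{n-1}_-\|_{L^\infty}+\|f^n-f^{n-1}\|_{L^\infty}$, we get $\zeta^n\ge-c_n$. As $\|f^n-f^{n-1}\|_{L^\infty}\le C\tau$, we conclude that
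\begin{equation}\label{bounds}
-C\le\zeta^n\le\phi^n+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 3: The source term.} We claim that, almost everywhere in $\Omega$,
\begin{equation}\label{source}
\tau\sum\zeta^ng(u^{n-1})\le o(1).
\end{equation}
Let $w^n=u^n-z^n$. Then $w^n\le u^n$ and $w^J=u^J$. By \eqref{bounds}, the $w^n$ are uniformly bounded and
$$-\tau\,o(1)\le w^n-w^{n-1}\le C\tau.$$
Let $G$ be a primitive of $g$ in its second variable. Since $g(u^{n-1})\ge g(w^{n-1})$,
\begin{align*}
\tau\sum\zeta^ng(u^{n-1})&=\sum(u^n-u^{n-1})g(u^{n-1})-\sum(w^n-w^{n-1})g(u^{n-1})\\
&\le\sum(u^n-u^{n-1})g(u^{n-1})-\sum(w^n-w^{n-1})g(w^{n-1})+o(1)\\
&=\big[G(u^J)-G(u^0)\big]-\big[G(w^J)-G(w^0)\big]+o(1).
\end{align*}
The last line equals $G(w^0)-G(u^0)+o(1)$. As $g\ge0$ and $w^0\le u^0$, this proves \eqref{source}.

\smallskip
\noindent\emph{Step 4: Testing the equation for $v$.} Let $I=\tau\sum\int\zeta^n\psi^n$. We multiply the equation $\psi^{n-1}-\mu\Delta v^{n-1}=g(u^{n-1})$ by $\tau\zeta^n$, integrate by parts twice, and sum. By \eqref{scheme} and \eqref{source},
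\begin{equation}\label{test}
I+\mu\int\sum v^{n-1}\Big[(f^n-f^{n-1})-(\zeta^n-\zeta^{n-1})-\tau\sigma^n\Big]\le o(1).
\end{equation}
Since $(F^*)'(f(v))=v$, the first sum is
$$\sum v^{n-1}(f^n-f^{n-1})=F^*(f^J)-F^*(f^0)+o(1).$$
Summation by parts gives, for the second,
$$-\sum v^{n-1}(\zeta^n-\zeta^{n-1})=v^0\zeta^0-v^J\zeta^J+\tau\sum\zeta^n\psi^n+o(1).$$
For the third, put $\ell^n=f^n-\zeta^n+\Delta z^n$ for $0\le n\le J$. By \eqref{scheme}, $\ell^n-\ell^{n-1}=\tau\sigma^n$. By \eqref{signs}, $\ell^{n-1}\ge f^{n-1}$ on $\{\sigma^n>0\}$, so that $(F^*)'(\ell^{n-1})\ge v^{n-1}$ there. Since $F^*$ is convex and nonnegative,
$$\tau\sum v^{n-1}\sigma^n\le\sum\big(F^*(\ell^n)-F^*(\ell^{n-1})\big)\le F^*(\ell^J)=F^*(f^J-\zeta^J).$$
We insert these three relations into \eqref{test} and recall \eqref{defB}. This gives
\begin{equation}\label{upper}
(1+\mu)I\le\mu\int\Bc(\zeta^J,v^J)+\mu\int\big((v^0)^{p+1}+v^0\phi^0_-\big)+o(1).
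\end{equation}

\smallskip
\noindent\emph{Step 5: A lower bound for $I$.} Fix $\ep\in(0,1)$. Let $S^n$, $X^n$, $D^n$, $S_v^n$ be the values of $S$, $X$, $D$, $\partial_vS$ at $(\zeta^n,v^n+\ep)$. By \eqref{bounds}, these arguments stay in a compact subset of $\Rb\times(0,\infty)$ which does not depend on $\tau$. For $n\ge1$, $X^n$ and $D^n$ belong to $H_0^1(\Omega)$. Since $S$ is $C^1$ and convex in $\zeta$,
$$S^n-S^{n-1}\le X^n(\zeta^n-\zeta^{n-1})+\tau S_v^{n-1}\psi^{n-1}+\tau\,o(1).$$
By \eqref{signs}, $X^n\sigma^n\ge0$. So \eqref{scheme} gives
$$\int X^n(\zeta^n-\zeta^{n-1})\le\tau\int\big(-\nabla X^n\cdot\nabla\zeta^n+X^nf'(v^n)\psi^n\big)+\tau\,o(1).$$
By \eqref{defD}, Lemma \ref{lem:S}$(i)$ and \eqref{bounds},
$$\big(X^nf'(v^n)+S_v^n\big)\psi^n\le(\zeta^n-D^n)\psi^n+C\Big(1-\frac{f'(v^n)}{f'(v^n+\ep)}\Big).$$
Since $D^n\ge0$ and $g\ge0$, the equation for $v$ gives
$$-\int D^n\psi^n\le\mu\int\nabla D^n\cdot\nabla v^n .$$
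We now sum over $n$. Shifting the index in $\tau\sum S_v^{n-1}\psi^{n-1}$ costs $o(1)$. The gradient terms have a nonpositive sum, by Lemma \ref{lem:S}$(iv)$ with $\kappa=1-1/\mu$. Hence
\begin{equation}\label{lower}
\int S^J\le\int S^0+I+r(\ep)+o(1),\qquad r(\ep)=C\int_0^T\!\!\int\Big(1-\frac{f'(v)}{f'(v+\ep)}\Big).
\end{equation}
Since $v>0$ in $\Omega\times(0,T]$, dominated convergence shows that $r(\ep)\to0$ as $\ep\to0$.

\smallskip
\noindent\emph{Step 6: Conclusion.} As $\zeta^J\le0$, Lemma \ref{lem:S}$(iii)$ gives
$$S^J\ge\Bc(\zeta^J,v^J+\ep)\ge\Bc(\zeta^J,v^J)-r_1(\ep).$$
Here $r_1(\ep)\to0$ as $\ep\to0$, uniformly in $\tau$, by \eqref{bounds} and the continuity of $\Bc$. We multiply \eqref{lower} by $1+\mu$ and use \eqref{upper}:
$$\int\Bc(\zeta^J,v^J)\le(1+\mu)\int S^0+\mu\int\big((v^0)^{p+1}+v^0\phi_-^0\big)+C\big(r(\ep)+r_1(\ep)\big)+o(1).$$
Finally, $\zeta^J\le\min\{0,\phi^J+o(1)\}$, and $\Bc$ is continuous and decreasing in $\zeta\le0$. So $\Bc(\zeta^J,v^J)\ge\Bc(-\phi_-^J,v^J)-o(1)$. We let $\tau\to0$, and then $\ep\to0$.
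\end{proof}

\section{Behavior of blowup solutions.}\label{sec:blow}

In this section we prove Theorem \ref{theo2}. The universal estimate in $(i)$ is contained in Proposition \ref{prop:univ}.

Let $x_n\in\RN$, $t_n\to T$ and $r_n=\sqrt{T-t_n}$. Consider
\begin{equation}\label{resc}
\big(r_n^{2\alpha}u,\ r_n^{2\beta}v\big)(x_n+r_ny,\ T+r_n^2s).
\end{equation}
By Proposition \ref{prop:univ} and Theorem \ref{theo1}, a subsequence converges in $C^{2,1}_{loc}(\RN\times(-\infty,0))$ to $(\bar u_{T_0},\bar v_{T_0})$ for some $T_0\in[0,\infty]$, where $T_0=\infty$ stands for the zero solution. Put
$$U=u/\bar u_T,\qquad V=v/\bar v_T.$$
Evaluating at $(y,s)=(0,-1)$, we find that, as $t\to T$, uniformly in $x$,
\begin{equation}\label{asy}
\begin{gathered}
U\le1+o(1),\qquad V=U^{\beta/\alpha}+o(1),\qquad\sqrt{T-t}\,|\nabla U|=o(1),\\
(T-t)\,\partial_tU=-\alpha U\big(1-U^{1/\alpha}\big)+o(1).
\end{gathered}
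\end{equation}

The next lemma is a version, for all $\mu$, of the criterion of Giga and Kohn \cite{GK89} which excludes blowup below a threshold.

\begin{lemma}[Smallness at one point excludes blowup]\label{lem:small}
There are $\theta_*\in(0,\frac12)$, $t_*<T$ and $C$ with the following property. If $t_*\le t_1<T$ and $U(x_0,t_1)\le\theta_*$, then, with $r=\sqrt{T-t_1}$,
$$u\le Cr^{-2\alpha},\qquad v\le Cr^{-2\beta}\qquad\text{for }|x-x_0|\le r/2,\quad t_1\le t<T.$$
\end{lemma}

\begin{proof}
Choose $\theta_*>0$ with $2\theta_*\le4^{-\alpha}$ and $(2\theta_*)^{\beta/\alpha}<4^{-\beta}$. By \eqref{asy}, there is $t_*$ such that for $t\ge t_*$ we have $\sqrt{T-t}\,|\nabla U|\le\theta_*$, $\partial_tU<0$ wherever $U=2\theta_*$, and $V\le4^{-\beta}$ wherever $U\le2\theta_*$. Then $U\le2\theta_*$ for $|x-x_0|\le r$ at time $t_1$, and hence at all later times. So in the cylinder $\mathcal C=\{|x-x_0|\le r,\ t_1\le t<T\}$,
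$$u\le\Gamma\big(4(T-t)\big)^{-\alpha},\qquad v\le\gamma\big(4(T-t)\big)^{-\beta}.$$
For $\ep_0\in(0,1)$ let
$$\varrho=T-t+\ep_0r^2\big(1-|x-x_0|^2/r^2\big)^2 .$$
In $\mathcal C$ we have $|\Delta\varrho|\le C\ep_0$ and $|\nabla\varrho|^2\le16\ep_0\varrho$. If $\ep_0$ is small, depending only on $N,p,q,\mu$, then
$$(\partial_t-\Delta)\varrho^{-\alpha}\ge\tfrac\alpha2\varrho^{-\alpha-1},\qquad(\partial_t-\mu\Delta)\varrho^{-\beta}\ge\tfrac\beta2\varrho^{-\beta-1}.$$
So $\big(\Gamma(2\varrho)^{-\alpha},\gamma(2\varrho)^{-\beta}\big)$ is a supersolution of \eqref{PS} in $\mathcal C$. On the parabolic boundary $\varrho\le2(T-t)$, so it lies above $(u,v)$ there, and hence in all of $\mathcal C$. Since $\varrho\ge\frac9{16}\ep_0r^2$ for $|x-x_0|\le r/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
$(i)$ Suppose that $\|U(t)\|_{L^\infty}<1$ and $\|V(t)\|_{L^\infty}<1$ at some time. Then $(u,v)$ lies below $(\bar u_{T'},\bar v_{T'})$ for some $T'>T$, and cannot blow up at $T$. So one of the two norms is at least $1$ at each time. By \eqref{asy}, both tend to $1$.

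$(ii)$ Let $a$ be a blowup point. By Lemma \ref{lem:small}, $U(a,t)>\theta_*$ for $t\ge t_*$. Fix $\ep>0$. By \eqref{asy}, there is $c>0$ such that $\partial_tU\le-c/(T-t)$ whenever $\theta_*\le U\le1-\ep$ and $t$ is close to $T$. If $U(a,t)\le1-\ep$ at such a time, then $U(a,\cdot)$ would reach $\theta_*$ before $T$, which is impossible. So $U(a,t)\to1$, and $(ii)$ follows from the first line of \eqref{asy}.

$(iii)$ We prove the first inequality; the second is proved in the same way. If it fails, there are $\ep>0$ and points $(x_n,\hat t_n)$ at which
\begin{equation}\label{fail}
|\Delta u|>\ep v^p+n .
\end{equation}
By interior estimates, $\hat t_n\to T$. Let $t_n$ be the first time in $[t_*,\hat t_n]$ at which $U(x_n,\cdot)\le\theta_*$, and let $t_n=\hat t_n$ if there is no such time. If $t_n$ stayed away from $T$ along a subsequence, Lemma \ref{lem:small} and interior estimates would bound $\Delta u(x_n,\hat t_n)$. Hence $t_n\to T$.

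For large $n$ we then have $U(x_n,t_n)\ge\theta_*$. So the limit of \eqref{resc} along a subsequence has $T_0<\infty$. If $t_n=\hat t_n$ for infinitely many $n$, the convergence at $(0,-1)$ gives $\Delta u/v^p\to0$ at $(x_n,\hat t_n)$, which contradicts \eqref{fail}.

Otherwise $U(x_n,t_n)=\theta_*$ for large $n$, so $0<T_0<\infty$. By Lemma \ref{lem:small} and part $(i)$, the functions \eqref{resc} are uniformly bounded in $B_{1/2}\times[-2,0)$. By the Schauder estimates, they converge with their second space derivatives uniformly in $B_{1/4}\times[-1,0)$. The limit is independent of $y$ and bounded away from $0$ there. Again $\Delta u/v^p\to0$ at $(x_n,\hat t_n)$, which contradicts \eqref{fail}.
\end{proof}

\appendix

\section{An elementary lemma.}

We recall the doubling lemma of \cite{PQS1} in the form used above.

\begin{lemma}[Doubling]\label{lem:doubling}
Let $\mathcal O\subset\Rb^{N+1}$ be open, let $M:\mathcal O\to[0,\infty)$ be continuous, and let $K>0$. Suppose that $M(\bx)>0$ and $Q(\bx,2K/M(\bx))\subset\mathcal O$. Then there is $\bx'$ with $M(\bx')\ge M(\bx)$ such that
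$$Q\big(\bx',K/M(\bx')\big)\subset Q\big(\bx,2K/M(\bx)\big),\qquad M\le2M(\bx')\ \text{ in }Q\big(\bx',K/M(\bx')\big).$$
\end{lemma}

\begin{proof}
Start with $\bx_0=\bx$. If $\bx_j$ does not have the last property, choose $\bx_{j+1}\in Q(\bx_j,K/M(\bx_j))$ with $M(\bx_{j+1})>2M(\bx_j)$. Then $M(\bx_j)\ge2^jM(\bx)$, so all these balls lie in the compact set $Q(\bx,2K/M(\bx))$. Since $M$ is bounded there, the process stops.
\end{proof}

\end{document}
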